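\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}

\def\G{{\mathcal G}}
\def\D{{\mathcal D}}
\def\I{{\mathcal I}}
\def\cC{{\mathcal C}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cQ{{\mathcal Q}}
\def\cW{{\mathcal W}}
\def\KK{\boldsymbol{K}}
\def\mo{{\mathfrak o}}
\def\mm{{\mathfrak m}}
\def\A{{\mathbb A}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\rH{{\rm H}}
\def\ra{\rightarrow}
\def\eps{\varepsilon}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\pr}{{\rm pr}}

\begin{document}

\title{Galois theory and rational sections}
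\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a homomorphism of abelian pro-$\ell$ Galois groups which
preserves commuting pairs is induced by a place, provided it is geometric
on one subfield of dimension two. This proves the minimalistic section
conjecture of Bogomolov, Rovinsky and Tschinkel over all algebraically
closed fields, including $\bar{\F}_p$ and $\bar{\Q}$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

A basic question of birational anabelian geometry is which homomorphisms
between Galois groups of function fields have a geometric origin.
Let $L$ be a function field of dimension $\ge 2$ over an algebraically
closed field $l$, and let $\ell$ be a prime different from its
characteristic. Following Bogomolov, one retains only the maximal abelian
pro-$\ell$-quotient $\G^a_L$ of the Galois group, together with its
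{\em commuting pairs}. For isomorphisms, these data suffice: they
determine the perfect closure of $L$. Over $\bar{\F}_p$ this is due to
Bogomolov--Tschinkel and Pop \cite{bt0}, \cite{bt1}, \cite{pop}; arbitrary
algebraically closed ground fields are treated in the recent preprint
\cite{oai}. For analogs in Milnor K-theory, see \cite{cp}, \cite{t22}.

Less is known about other homomorphisms. Bogomolov and Tschinkel
\cite[Theorem 11]{gtpg} related homomorphisms
$$
K^\times/k^\times\ra L^\times/l^\times
$$
preserving algebraic dependence to valuations and to powers of field
embeddings, for function fields over algebraic closures of finite fields.
With Rovinsky \cite{brt}, they extended the construction of valuations to
arbitrary fields, under a technical assumption. However, a homomorphism
$\G^a_L\ra \G^a_K$ is dual to a map
$$
\psi:K^\times\ra \hat L:=\varprojlim L^\times/L^{\times \ell^n},
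$$
whose values are {\em infinite} products of functions. The results of
\cite{gtpg} and \cite{brt} apply only when $\psi$ is {\em rational}, i.e.,
takes values in $L^\times/l^\times$. The {\em minimalistic section
conjecture} \cite[Conjecture 1]{brt} makes no such assumption. It asserts
that a fibration $X\ra Y$, with $\dim Y\ge 2$, has a rational section after
a purely inseparable base change whenever
$\G^a_{k(X)}\ra\G^a_{k(Y)}$ has a section preserving commuting pairs.

Here we prove that it is enough to control $\psi$ on a single subfield
$k(u,v)\subset K$. If it is a power of a field embedding there, then it is
a power of a field embedding of the residue field of some valuation of $K$
(Theorem~\ref{thm:main}). The field $K$ is arbitrary, and so is the
algebraically closed field $l$. The section conjecture of \cite{brt}
follows, together with a description of all sections
(Corollary~\ref{coro:section}).

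The main difficulty is that an element of $\hat L$ may have infinitely many
zeros, of unbounded degree. Over a countable field, no counting argument
places them in an algebraic family. We regard these zeros as curves on
the members of a family of Kummer covers, and use Chebotarev's theorem to
carry their classes to a degenerate member. This yields correspondences
with covers of $\P^1$, and then an Albanese map which contracts the zeros
(Sections~\ref{sect:cycles} and \ref{sect:kummer}). In
Section~\ref{sect:places} we recover the place from the resulting
fibrations.

Several ingredients have antecedents. Degenerations were used by Koll\'ar
\cite{kollar} to constrain degrees of curves. Abelian birational sections
are related to zero-cycles of degree one in \cite{ew}. Fibrations are
produced from infinite collections of divisors in \cite{bps}, and, by means
of degree bounds, in \cite{oai}.

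\section{Valuations and Galois groups}
\label{sect:val}

For any field $K$, put
$$
\G^a_K:=\Hom(K^\times,\Z_\ell),\qquad
\hat K:=\varprojlim K^\times/K^{\times\ell^n}.
$$
Elements of $\G^a_K$ extend to $\hat K$. We say that
$\gamma,\gamma'\in\G^a_K$ {\em commute} if
$$
\gamma(x)\gamma'(1-x)=\gamma'(x)\gamma(1-x)
\quad\text{for all } x\neq 0,1.
$$
For a valuation $\nu$ of $K$, possibly trivial, we write $\mo_\nu$,
$\mm_\nu$ and $\KK_\nu$ for its ring, maximal ideal and residue field. Let
$\I^a_\nu\subseteq \D^a_\nu\subseteq\G^a_K$ be the annihilators of
$\mo_\nu^\times$ and of $1+\mm_\nu$. Elements of the groups $\I^a_\nu$ are
called {\em inertia elements}. We will use the theorem on commuting pairs,
proved in \cite{BT} for function fields and in \cite{t17} in general
(see also \cite[Section 2]{t19}).

\begin{thm}
\label{thm:pairs}
Let $K$ be a field.
\begin{enumerate}
\item If $\gamma,\gamma'\in\G^a_K$ commute and are linearly independent,
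then a nonzero linear combination of them is an inertia element.
\item For an inertia element $\iota$ there is a coarsest valuation $\nu$
with $\iota\in\I^a_\nu$. Every element commuting with $\iota$ lies in
$\D^a_\nu$.
\end{enumerate}
\end{thm}

A {\em function field} is a finitely generated extension $L$ of an
algebraically closed field $l$ of characteristic $\neq\ell$. We fix an
isomorphism $\Z_\ell(1)\simeq\Z_\ell$ over $l$, and display Tate twists
only when Galois actions matter. Then $\G^a_L$ is the Galois group of the
maximal abelian pro-$\ell$-extension of $L$. By the Merkurjev--Suslin
theorem, two elements commute exactly when their lifts to the maximal
abelian-by-central pro-$\ell$ Galois group commute \cite{t17}. Thus our
terminology agrees with that of \cite{brt}.

The group $L^\times/l^\times$ is free abelian. It embeds into $\hat L$,
which is torsion-free and is the continuous dual of $\G^a_L$. For a finite
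extension $L'/L$, the norm shows that $\hat L\ra\hat L'$ is injective; it
is bijective if $L'/L$ is purely inseparable. We write $L^i\subset\bar L$
for the perfect and algebraic closures. Identities involving elements of
$\hat L$ and of $\bar L^\times$ are understood in $\hat L'$, for a
sufficiently large finite $L'/L$.

We identify a prime divisor $w$ on a normal model of $L$ with the
corresponding {\em divisorial} valuation $w\in\G^a_L$, and write $L_w$ for
the completion. Then $\hat L_w$ is the $\ell$-adic completion of the free
abelian group $L^\times/l^\times(1+\mm_w)$. Hence $a\in\hat L$ is trivial
in $\hat L_w$ if and only if it is annihilated by $\D^a_w$.

If $Y$ is a normal projective surface with function field $L$ and
$a\in\hat L$, then $w(a)$ tends to zero as $w$ runs over the curves of $Y$,
and
\begin{equation}
\label{eqn:product}
\sum_{w\subset Y}w(a)\deg(w)=0\in\Z_\ell.
\end{equation}
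Here the degree is taken with respect to any line bundle on $Y$.

\section{$\Z_\ell$-version of the section conjecture}
\label{sect:version}

A homomorphism $\psi:K^\times\ra\hat L$ has a dual
$$
\psi^*:\G^a_L\ra\G^a_K,\qquad \gamma\mapsto\gamma\circ\psi,
$$
and every continuous homomorphism $\G^a_L\ra\G^a_K$ arises in this way.

\begin{exam}
\label{exam:main}
Let $\nu$ be a valuation of $K$, let $\phi:\KK_\nu\ra L^i$ be an embedding,
and let $\eps\in\Z_\ell$. Suppose that
\begin{equation}
\label{eqn:standard}
\psi(x)=\phi(\bar x)^\eps\quad\text{for all } x\in\mo_\nu^\times,
\end{equation}
where $\bar x$ is the residue of $x$. Then $\psi^*$ preserves commuting
pairs. Indeed, if $x$ and $1-x$ are units, the required identity is
inherited from $L^i$. Otherwise, two of the elements
$1,\psi(x),\psi(1-x)$ coincide.
\end{exam}

\begin{thm}
\label{thm:main}
Let $L$ be a function field over an algebraically closed field $l$ of
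characteristic $\ne\ell$, let $K$ be any field, and let
$\psi:K^\times\ra\hat L$ be a homomorphism. Assume that
\begin{itemize}
\item[(a)] $\psi^*$ preserves commuting pairs;
\item[(b)] on some subfield $F=k(u,v)\subset K$, with $k$ algebraically
closed, we have $\psi=\phi_0^\eps$, where $0\neq\eps\in\Z_\ell$ and
$\phi_0:F\ra L$ is an embedding with $\phi_0(u),\phi_0(v)$ algebraically
independent over $l$.
\end{itemize}
Then there exist a valuation $\nu$ of $K$, trivial on $F$, and an embedding
$\phi:\KK_\nu\ra L^i$ extending $\phi_0$, such that \eqref{eqn:standard}
holds. The pair $(\nu,\phi)$ is unique.
\end{thm}

\begin{coro}
\label{coro:section}
Let $L=k(Y)$ be a function field of dimension $\ge2$ over an algebraically
closed field $k$ of characteristic $\neq\ell$, and let $K$ be any extension
of $L$. A continuous section of $\G^a_K\ra\G^a_L$ preserves commuting pairs
if and only if its image lies in $\D^a_\nu$, for a valuation $\nu$ of $K$
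which is trivial on $L$ and has $\KK_\nu/L$ purely inseparable. This
valuation is unique.

In particular, let $X\ra Y$ be a proper dominant morphism of varieties and
$K=k(X)$. If such a section exists, then the generic fiber has a point over
a finite purely inseparable extension of $L$.
\end{coro}

\begin{proof}
The dual $\psi$ of the section restricts to the canonical map on
$L^\times$. If the section preserves commuting pairs, apply
Theorem~\ref{thm:main} with algebraically independent $u,v\in L$. By
uniqueness in the case $K=L$, the valuation $\nu$ is trivial on $L$ and
$\phi$ is the identity on $L$. By \eqref{eqn:standard}, $\psi$ is trivial
on $1+\mm_\nu$.

Conversely, if $\nu$ is as stated, then \eqref{eqn:standard} holds with
$\eps=1$ for the $L$-embedding $\KK_\nu\ra L^i$. So
Example~\ref{exam:main} applies, and $\nu$ is unique. For the last claim,
take the center of $\nu$ on the generic fiber.
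\end{proof}

\begin{rema}
Over algebraic closures of finite fields, (b) holds as soon as the
restriction of $\psi$ to one group $k(u,v)^\times/k^\times$ is rational,
injective, and satisfies the assumptions of \cite[Theorem 11]{gtpg}; this
is the injective case of that theorem. Nothing is assumed about
rationality on the rest of $K$.

A one-dimensional subfield would not suffice: if $\dim L=1$, then commuting
elements of $\G^a_L$ are proportional, and every $\psi$ satisfies (a). We
do not classify the homomorphisms for which (b) fails. These include the
degenerate cases of \cite{gtpg}, in which the units of a valuation map into
a one-dimensional subfield.
\end{rema}

We turn to the proof of Theorem~\ref{thm:main}. Rescaling $\psi$ by a unit
of $\Z_\ell$, we assume that $\eps$ is a power of $\ell$. We identify $F$
with $\phi_0(F)$. Then $k\subseteq l$, since $k^\times$ is divisible. The
assumptions persist when $L$ is replaced by a finite extension.

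Call a divisorial valuation $w$ of $L$ {\em admissible} if some element of
$F$ is a $w$-unit with nonconstant residue, i.e., with residue outside $l$.
On a given model, all but finitely many prime divisors are admissible,
because the dominant rational map $(u,v)$ to $\P^2$ contracts only finitely
many of them to points.

\begin{lemm}
\label{lemm:local}
For every admissible $w$ there is a valuation $\nu_w$ of $K$ such that
\begin{enumerate}
\item $w(\psi(x))=0$ for $x\in\mo_{\nu_w}^\times$;
\item $\psi(x)=1$ in $\hat L_w$ for $x\in1+\mm_{\nu_w}$;
\item $\nu_w$ and $w$ have the same restriction to $F$;
\item if $w(\psi(x))\neq0$ and $w(\psi(1+x))=0$, then $\nu_w(x)>0$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $f_0\in F$ be a $w$-unit with nonconstant residue. We claim that
$\iota:=\psi^*(w)$ is an inertia element; we may assume $\iota\ne0$. The
residues of $f_0$ and $1-f_0$ are multiplicatively independent modulo
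$l^\times$. So there is a $\gamma\in\D^a_w$ for which
$0,\gamma(f_0),\gamma(1-f_0)$ are distinct. Since $w$ and $\gamma$ commute,
so do $\iota$ and $\psi^*(\gamma)$. They are independent, as $\iota$
vanishes on $f_0$ and $1-f_0$. By Theorem~\ref{thm:pairs}, some
$\iota'=r\iota+r'\psi^*(\gamma)\neq0$ is an inertia element. Two of the
values $0,\iota'(f_0),\iota'(1-f_0)$ then coincide. Thus $r'=0$, which
proves the claim.

Let $\nu_w$ be the coarsest valuation with $\iota\in\I^a_{\nu_w}$. Then
(1) holds, and $\psi^*(\D^a_w)\subseteq\D^a_{\nu_w}$ gives (2).

By (1), every $\nu_w$-unit in $F$ is a $w$-unit. If the converse fails,
there is a $w$-unit $f\in F$ with $\nu_w(f)>0$. Inverting $f_0$ if
necessary, we have $\nu_w(ff_0)>0$ as well. One of $f,ff_0$, say $f'$, has
nonconstant residue. Then $(1-f')^\eps\neq1$ in $\hat L_w$, contradicting
(2). So the two restrictions have the same units, and (3) follows.

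In (4), neither $x$ nor $(1+x)/x$ is a unit, by (1). Hence $\nu_w(x)>0$.
\end{proof}

\section{Cycles and monodromy}
\label{sect:cycles}

This section contains three geometric lemmas, independent of $\psi$.
Throughout, $\kappa$ is an algebraically closed field of characteristic
$\neq\ell$.

There are only finitely many roots of unity of bounded degree over
$\Q_\ell$. So, for a continuous representation of a profinite group over a
finite extension of $\Q_\ell$, there is an $N\geq 1$ such that every root
of unity occurring as an eigenvalue has order dividing $N$. Consider the
following property of a representation:
\begin{itemize}
\item[$(*)$] some element has no root of unity among its eigenvalues.
\end{itemize}
It passes to finite direct sums. Indeed, for each summand the condition
$\det(\gamma^N-1)\neq0$ defines a nonempty open subset of the identity
component of the Zariski closure of the image, and the image meets the
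intersection of these subsets.

\begin{lemm}
\label{lemm:spec}
Let $\cW\ra\A^r_\kappa$, $r\geq 1$, be a projective morphism and $\sigma$
a line bundle on $\cW$, both defined over a finitely generated field
$\kappa_0\subset\kappa$. Assume that the fiber $W_t$ contains a curve of
$\sigma$-degree $\not\equiv0 \bmod \ell^m$, for all $t$ in a dense open
subset whose coordinates are algebraic over the prime field.

Then, for every extension $\Omega_0/\kappa_0$, every $t\in\A^r(\Omega_0)$
and every $\gamma\in\Aut(\bar\Omega_0/\Omega_0)$, there is a linear form
$$
\xi:\rH^2(W_{\bar t},\Z_\ell(1))\ra\Z_\ell,\qquad
\xi(\sigma)\not\equiv0\bmod\ell^m,
$$
which is invariant under a positive power of $\gamma$.
\end{lemm}

\begin{proof}
Spread out the family over $S=\A^r\times Z$, where $Z$ is a smooth variety
over the prime field with function field $\kappa_0$. Curves specialize to
$1$-cycles of the same degree. Hence there is a dense open $U\subset S$
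such that the geometric fiber over each closed point of $U$ contains a
curve of degree $\not\equiv0\bmod\ell^m$. We shrink $U$ so that the groups
$\rH^2(W_{\bar s},\Z_\ell(1))$ form a lisse sheaf. Let $\Lambda$ be the
$\Z_\ell$-dual of its geometric generic stalk, and choose $N$ as above.
The set
$$
\{\gamma\in\pi_1(U)\mid \gamma^N\xi=\xi \text{ for some }\xi\in\Lambda
\text{ with }\xi(\sigma)\not\equiv0\bmod\ell^m\}
$$
is closed, by compactness of $\Lambda$.

This set contains the decomposition groups of all closed points of $U$.
Indeed, the class of a curve in the fiber is fixed by a power of any
element $\gamma$ of such a group, and hence by $\gamma^N$. The union of
these groups is dense, by Chebotarev's theorem in positive characteristic
and by Hilbert's irreducibility theorem in characteristic zero. So the set
is all of $\pi_1(U)$.

Now let $s\in S$ be the image of $t$; it need not lie in $U$. Lift the
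given $\gamma$ to a decomposition group of $s$ in the absolute Galois group
of the generic point $\eta$ of $S$. The specialization map
$\rH^2(W_{\bar s},\Z_\ell(1))\ra\rH^2(W_{\bar\eta},\Z_\ell(1))$ is
equivariant and preserves $\sigma$. Compose it with the form found above.
\end{proof}

The next lemma uses the Radon transform
(\cite{bry}, \cite[Chapter IV, Section 2]{kw}). Combined with the
decomposition theorem \cite{bbd}, it gives the following statement. Let
$P$ be a nonconstant irreducible perverse $\bar\Q_\ell$-sheaf of geometric
origin on a projective space $\P$. Then the local system formed by the
groups $\rH^{-1}(H,P)$, for general hyperplanes $H$, is the direct sum of
the constant system $\rH^{-1}(\P,P)$ and of a system which is irreducible
or zero.

\begin{lemm}
\label{lemm:mono}
Let $Y$ be a normal projective surface over $\kappa$, and $\cL$ the cube of
a very ample line bundle. Let $G$ be a finite abelian $\ell$-group, $Y_G$
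the normalization of $Y$ in a $G$-Galois algebra over $\kappa(Y)$, and
$Y_G^\circ$ its smooth locus. Let $B_G\subset Y_G$ be the preimage of the
geometric generic member $B$ of $|\cL|$. Then $B_G$ is smooth, the map
$$
\rH^1(Y_G^\circ,\Z_\ell)\ra\rH^1(B_G,\Z_\ell)
$$
is injective with torsion-free cokernel, and the monodromy representation
on the cokernel, tensored with $\Q_\ell$, satisfies $(*)$.
\end{lemm}

\begin{proof}
{\em Step 1.} By Bertini's theorems \cite{jou}, $B$ is smooth, avoids the
singular points of $Y$, and is transversal to the branch curve. Since the
cover is tame, $B_G$ is smooth and lies in $Y_G^\circ$. The preimage of $B$
in any irreducible finite cover of $Y$ is irreducible. So restriction is
injective with $\Z/\ell$-coefficients, which gives the second claim.

Decompose $\rH^1(B_G,\bar\Q_\ell)$ by characters $\chi$ of $G$. Apply the
statement above to the intersection complex of the rank one local system
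attached to $\chi$. Its $\rH^{-1}$ is
$\rH^1(Y_G^\circ,\bar\Q_\ell)_\chi$. Thus the $\chi$-part $V_\chi$ of the
cokernel is irreducible or zero.

{\em Step 2.} Let $y$ be a smooth point of $Y$ outside the branch curve.
The sections of $\cL$ vanishing twice at $y$ generate $\mm_y^2/\mm_y^3$ and
embed $Y\setminus y$. A general such section defines a curve with one node,
transversal to the branch curve, whose preimage in each component of $Y_G$
is irreducible. The whole preimage has $|G|$ nodes, permuted freely. So
$\rH^1$ of its dual graph is the regular representation of $G$.

By \cite[Expos\'e IX]{sga7}, the local monodromy around this curve is
unipotent, and the image of its logarithm is $\rH^1$ of the dual graph.
Hence the logarithm has rank one on each $V_\chi$.

{\em Step 3.} Let $\Gamma$ be the identity component of the algebraic
monodromy group of $V_\chi$. By Clifford's theorem, $V_\chi$ is a sum of
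conjugate irreducible $\Gamma$-modules. So on each summand $V'$ some
element of ${\rm Lie}(\Gamma)$ acts as a rank one operator $e\otimes e^*$.
For general $\gamma_1,\dots,\gamma_{\dim V'}\in\Gamma$, the vectors
$\gamma_je$ and the covectors $\gamma_je^*$ form bases. The sum of the
corresponding conjugates of $e\otimes e^*$ is then invertible on $V'$.
It follows that a general element of ${\rm Lie}(\Gamma)$ is invertible on
$V_\chi$. Therefore $\det(\gamma^N-1)$ does not vanish identically on
$\Gamma$, and $V_\chi$ satisfies $(*)$.
\end{proof}

Now let a finite abelian $\ell$-group $G$ act on smooth projective curves
$B'$ and $X'$ over an algebraically closed field of characteristic
$\neq \ell$. The curves may be disconnected. We assume that the actions are
free outside finite sets, and that $X'/G=\P^1$. Put $Q=(B'\times X')/G$,
and let $\sigma$ be the pullback of $\cO_{\P^1}(1)$ to $Q$. Let
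$$
\tr:\rH^2(B'\times X',\Z_\ell)\ra\rH^2(Q,\Z_\ell)
$$
be the transfer; followed by pullback, it gives $\sum_{g\in G}g$. By
Poincar\'e duality on $B'$, a linear form $\xi$ on $\rH^2(Q,\Z_\ell)$
defines a $G$-equivariant map
\begin{equation}
\label{eqn:theta}
\theta_\xi:\rH^1(X',\Z_\ell)\ra\rH^1(B',\Z_\ell),\quad
\langle\beta,\theta_\xi(\alpha)\rangle=\xi(\tr(\beta\boxtimes\alpha)).
\end{equation}

\begin{lemm}
\label{lemm:index}
Assume that a subgroup $G'\simeq(\Z/\ell)^r$ of $G$, $r\ge2$, stabilizes a
component of $X'$. If $\theta_\xi=0$, then $\ell^{r-2}$ divides
$\xi(\sigma)$.
\end{lemm}

\begin{proof}
The image $Q^\circ\subset Q$ of the free locus is smooth, with finite
complement. By Poincar\'e duality, $\xi$ is given by a class in
$\rH^2(Q^\circ,\Z_\ell)$. Since $\theta_\xi=0$, this class is a
$\Q_\ell$-combination of components of fibers of the two projections. By
the Kummer sequence, the $\Z_\ell$-span of the divisor classes is saturated
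in $\rH^2(Q^\circ,\Z_\ell)$. So $\xi$ is a $\Z_\ell$-combination of
divisors.

A divisor on $Q$ pulls back to a $G$-invariant divisor on $B'\times X'$,
which induces a homomorphism between the Jacobians. The group of such
homomorphisms, tensored with $\Z_\ell$, acts faithfully on Tate modules.
As $\Z_\ell$ is flat over $\Z$, we may assume that $\xi$ is the class of a
divisor inducing the zero homomorphism. The restriction of its pullback to
$B'\times z$ is then a line bundle $\mathcal M$ of degree $\xi(\sigma)$,
which depends only on the component containing $z\in X'$. Hence we may take
$\mathcal M$ to be $G'$-invariant.

Let $G''\subseteq G'$ be the stabilizer of a component $B''\subseteq B'$.
The Schur multiplier of $G''$ is killed by $\ell$. So
$\mathcal M^{\otimes\ell}|_{B''}$ can be linearized, and is represented by
an invariant divisor. Stabilizers of points are cyclic, of order at most
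$\ell$. Thus $|G''|$ divides $\ell^2\deg(\mathcal M|_{B''})$. Summing over
$G'$-orbits of components, we find that $\ell^r$ divides
$\ell^2\deg(\mathcal M)$.
\end{proof}

\section{Kummer covers}
\label{sect:kummer}

We return to Theorem~\ref{thm:main}, and first pass to a surface. Complete
$u,v$ to a transcendence basis $u,v,z_1,\dots,z_s$ of $L/l$, and let
$\kappa\subset\bar L$ be the algebraic closure of $l(z_1,\dots,z_s)$.
Choose a finite Galois extension $M\subset\bar L$ of $\kappa(u,v)$, with
group $\Delta$, such that $L\subset M^i$. The composition
$K^\times\ra\hat L\ra\hat M$, still denoted by $\psi$, satisfies (a) and
(b) for the function field $M/\kappa$.

Let $\pi:Y\ra\P^2_\kappa$ be the normalization of the $(u,v)$-plane in $M$.
Every curve on $Y$ is admissible. Taking degrees with respect to
$\pi^*\cO(1)$, we define the {\em height} of $x\in K\setminus F$ by
$$
\delta(x):=-\sum_{w\subset Y,\ \nu_w(x)<0}w(\psi(x))\deg(w)\in\Z_\ell .
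$$

\begin{lemm}
\label{lemm:height}
Every ${\rm PGL}_2(F)$-orbit in $K\setminus F$ contains an element of
nonzero height.
\end{lemm}

\begin{proof}
Replacing $x$ by $(x-c_1)/(x-c_2)$, with general $c_1,c_2\in k$, we may
assume that $x$ is a $\nu_w$-unit for every zero or pole $w\subset Y$ of
$u$. By Lemma~\ref{lemm:local}, $\delta(ux)-\delta(x)$ equals $\eps$ times
the degree of the polar divisor of $u$, which is nonzero.
\end{proof}

For the rest of this section we fix an $x$ with $\delta:=\delta(x)\ne0$.
For $c\in k$, put
$$
a_c:=\psi(x-c),\qquad
Z_c:=\{w\subset Y\mid \nu_w(x-c)>0,\ w(a_c)\neq0\}.
$$
If $\nu_w(x)<0$, then $w(a_c)=w(\psi(x))$. So \eqref{eqn:product} gives
$$
\sum_{w\in Z_c}w(a_c)\deg(w)=\delta,
$$
and $Z_c$ is nonempty. For $w\in Z_c$ and $c'\neq c$, the element $x-c'$ is
a $\nu_w$-unit, and $w(a_{c'})=0$. In particular, the sets $Z_c$ are
disjoint.

Let $G$ run over the projective system of groups
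$\prod_{c\in k}\mu_{\ell^{n_c}}$, where almost all $n_c$ vanish. We
consider the following covers, which may be disconnected:
\begin{itemize}
\item the normal $G$-cover $Y_G\ra Y$ obtained by extracting the
$\ell^{n_c}$-th roots of the $a_c$;
\item the normal $G$-cover $X_G\ra\P^1$ obtained by extracting the
$\ell^{n_c}$-th roots of the $(T-c)^\eps$, where $T$ is the coordinate;
\item the cover $\cQ_G:=(Y_G\times X_G)/G\ra Y\times\P^1$, given by the
roots of the $(T-c)^\eps/a_c$.
\end{itemize}
We write $\sigma$ for the pullbacks of $\cO_{\P^1}(1)$.

Choose $e$ such that $\cL:=\pi^*\cO(e)$ is the cube of a very ample bundle.
Put $d:=e|\Delta|$, and choose $m$ with $d\delta\not\equiv0\bmod\ell^m$.
These numbers do not depend on $G$. For a pair $t=(h_0,h_1)$ of forms of
degree $d$ on $\P^2$, let $W_t\subset\cQ_G$ be the preimage of
$$
\{h_1T=h_0\}\subset\P^2\times\P^1 .
$$

\begin{lemm}
\label{lemm:curves}
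For general $t$ with coefficients in $k$, the surface $W_t$ contains a
curve of $\sigma$-degree $\not\equiv0\bmod\ell^m$.
\end{lemm}

\begin{proof}
Let $f\in M^\times$ represent $\psi(x)$ modulo $\ell^m$-th powers. We
require that the curves $h_0=0$ and $h_1=0$ meet transversally, outside the
branch locus of $\pi$ and outside the image of the divisor of $f$. The
graph $Y'\subset Y\times\P^1$ of $g:=h_0/h_1\in F$ is the blowup of $Y$ at
the base points. For a curve $w\subset Y'$, let $\deg_g(w)$ be the degree
of $g$ on $w$. If it is nonzero, then $w$ is admissible and all $g-c$,
$c\in k$, are $\nu_w$-units.

Apply \eqref{eqn:product} to $\psi(x-g)$ on $Y'$. Summing over curves with
$\deg_g(w)\ne0$, we obtain
$$
\sum_{\nu_w(x-g)>0}w(\psi(x-g))\deg_g(w)
=-\sum_{\nu_w(x)<0}w(\psi(x))\deg_g(w).
$$
Modulo $\ell^m$, only zeros and poles of $f$ contribute to the right side.
They avoid the base points, so $\deg_g(w)=d\deg(w)$ for them. Thus the
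right side is congruent to $d\delta$, and there is a $w$ with
$$
\nu_w(x-g)>0,\qquad \deg_g(w)\not\equiv0\bmod\ell^m .
$$
By Lemma~\ref{lemm:local}(2), $a_c=(g-c)^\eps$ in $\hat M_w$, for all $c$.
Hence the map ${\rm Spec}(M_w)\ra Y'$ lifts to $\cQ_G$. By properness, the
curve $w$ lifts birationally to a curve in $W_t$, of $\sigma$-degree
$\deg_g(w)$.
\end{proof}

Let $b$ be the generic section of $\cL$, and $\kappa(b)$ the field
generated by its coefficients. We work over the algebraic closure of
$\kappa(b)$. The curves $B_\tau=\{\tau b=0\}$, for $\tau\in\Delta$, are
distinct, and each is a geometric generic member of $|\cL|$. Let $B_G$ be
the {\em disjoint} union of their preimages in $Y_G$, and put
$$
Q_G:=(B_G\times X_G)/G,\qquad
H_G:=\bigoplus_{\tau\in\Delta}\rH^1(Y_G^\circ,\Z_\ell)
\subset\rH^1(B_G,\Z_\ell).
$$
By Lemma~\ref{lemm:mono}, the submodule $H_G$ is saturated.

\begin{prop}
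\label{prop:xi}
For every $G$ there is a linear form $\xi$ on $\rH^2(Q_G,\Z_\ell)$ such
that $\xi(\sigma)\not\equiv0\bmod\ell^m$ and $\theta_\xi$ takes values in
$H_G$.
\end{prop}

\begin{proof}
{\em Step 1.} The norm $h_1:=\prod_\tau\tau b$ is a form of degree $d$ on
$\P^2$. Let $W:=W_t$, for $t=(0,h_1)$. It is the union of the fiber of
$\cQ_G$ over $T=0$ and of the preimages of the surfaces
$B_\tau\times\P^1$. The disjoint union of these preimages is $Q_G$. Let
$\lambda:Q_G\ra W$ be the natural map, and $j:W^\circ\ra W$ the complement
of the fiber over $T=0$. Define a sheaf $\cC$ by
$$
0\ra j_!\Z_\ell(1)\ra\lambda_*\Z_\ell(1)\ra\cC\ra0 .
$$
It is supported on a curve, consisting of points over $T=0$ and of points
over the intersections $B_\tau\cap B_{\tau'}$. On the strata of a
stratification of this curve, $\cC$ is a sum of copies of $\Z_\ell(1)$.
Consider the exact sequence
\begin{equation}
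\label{eqn:mv}
\rH^1(W,\cC)\ra\rH^2_c(W^\circ,\Z_\ell(1))\ra\rH^2(Q_G,\Z_\ell(1))
\ra\rH^2(W,\cC).
\end{equation}
The last group is torsion-free, and the last map is determined by degrees
on components of fibers of the two projections of $Q_G$. So its kernel
$\Lambda$ is a direct summand containing all classes
$\tr(\beta\boxtimes\alpha)$ of \eqref{eqn:theta}. The generator of
$\rH^2_c(\P^1\setminus0,\Z_\ell(1))$ pulls back to a class on $W^\circ$
which maps to $\sigma$, both on $W$ and on $Q_G$.

{\em Step 2.} Let $\kappa_0\subset\kappa$ be a finitely generated field of
definition of the covers and group actions. The absolute Galois group of
$\kappa_0(b)$ acts on
$$
\rH^1(W,\cC)\otimes\Q_\ell\quad\text{and}\quad
H_G^\perp\otimes\rH^1(X_G,\Q_\ell(1)),
$$
where $H_G^\perp\subset\rH^1(B_G,\Z_\ell)$ is the orthogonal complement.
The first representation satisfies $(*)$, since Frobenius elements have
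weights $-1$ and $-2$ on it. The second satisfies $(*)$ by
Lemma~\ref{lemm:mono}, applied to each $B_\tau$: the Galois group of
$\kappa(b)$ acts trivially on $\rH^1(X_G,\Q_\ell(1))$, and $H_G^\perp$ is
dual to $\rH^1(B_G,\Z_\ell)/H_G$. Choose a $\gamma$ with no root of unity
among its eigenvalues on either space.

{\em Step 3.} By Lemmas~\ref{lemm:spec} and \ref{lemm:curves}, there is a
linear form on $\rH^2(W,\Z_\ell(1))$ which is invariant under a power of
$\gamma$, and whose value on $\sigma$ is not divisible by $\ell^m$. Pull it
back to $\rH^2_c(W^\circ,\Z_\ell(1))$. By the choice of $\gamma$, it
vanishes on the image of $\rH^1(W,\cC)$ in \eqref{eqn:mv}, and so defines
an invariant form on $\Lambda$. For the same reason, this form vanishes on
$\tr(\beta\boxtimes\alpha)$ for $\beta\in H_G^\perp$. Any extension $\xi$
of it to $\rH^2(Q_G,\Z_\ell(1))$ has the required properties.
\end{proof}

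\begin{prop}
\label{prop:pencil}
There exist a finite extension $M_1\subset\bar L$ of $M$, a smooth
projective model $Y_1$ of $M_1$, and a morphism $Y_1\ra C$ onto a smooth
curve, with $\kappa(C)$ algebraically closed in $M_1$, which have the
following property. For all but finitely many $c\in k$, there is a point
$q_c\in C$ whose fiber is integral and dominates a curve $w_c\in Z_c$.
\end{prop}

\begin{proof}
{\em Step 1.} Let $\Xi_G$ be the set of forms as in
Proposition~\ref{prop:xi}; it is nonempty and compact. For $G'\ra G$, write
$\pr$ for the induced maps of covers. Given $\xi'\in\Xi_{G'}$, put
$\xi:=\xi'\circ\pr^*$. Modulo torsion we have
$$
\tr(\beta\boxtimes\pr^*\alpha)=\pr^*\tr(\pr_*\beta\boxtimes\alpha),
$$
as one checks on $B_{G'}\times X_{G'}$. Hence
\begin{equation}
\label{eqn:compat}
\theta_{\xi'}\circ\pr^*=\pr^*\circ\theta_\xi .
\end{equation}
The invariants of $\ker(G'\ra G)$ in $H_{G'}\otimes\Q_\ell$ form
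$\pr^*H_G\otimes\Q_\ell$, so $\xi\in\Xi_G$. By compactness, there is a
compatible system $(\xi_G)\in\varprojlim\Xi_G$.

For large $G$, the stabilizer of a component of $X_G$ contains
$(\Z/\ell)^{m+2}$. Then $\theta_{\xi_G}\neq0$, by Lemma~\ref{lemm:index}.
Projecting to the summand of a suitable $\tau$, we obtain equivariant maps
$$
\theta_G:\rH^1(X_G,\Z_\ell)\ra\rH^1(Y_G^\circ,\Z_\ell),
$$
compatible as in \eqref{eqn:compat} and not all zero. Fix $G$ and $\alpha$
with $\theta_G(\alpha)\neq0$.

{\em Step 2.} Let $c$ be such that $n_c=0$ for this $G$, let $w\in Z_c$,
and let $D\subset Y_G$ be a curve over $w$. We claim that
$\theta_G(\alpha)$ vanishes in $\rH^1(\kappa(D),\Z_\ell)$.

Let $G'=G\times\mu_{\ell^n}$, the new factor corresponding to $c$, and let
$I\subset\mu_{\ell^n}$ be the subgroup of $\eps w(a_c)$-th powers. Its index
divides a number $\ell^i$ independent of $n$. Let $D'\subset Y_{G'}$ be a
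curve over $D$. Since $w(a_{c'})=0$ for $c'\neq c$, the group $I$ lies in
the inertia group of $D'$. So it acts trivially on $D'$, and the degree of
$D'\ra D$ divides $\ell^i$.

The group $I$ also fixes every point of $X_{G'}$ over $T=c$. Thus
$X_{G'}\ra X_{G'}/I$ is totally ramified at a point of each component, and
pushforward on $\rH^1(-,\Z_\ell)$ is surjective. As $\pr^*\alpha$ comes
from $X_{G'}/I$, we can write $\pr^*\alpha=\sum_{g\in I}g\alpha'$ with
$\alpha'\in\rH^1(X_{G'},\Z_\ell)$. Therefore
$$
\pr^*\theta_G(\alpha)|_{D'}=|I|\cdot\theta_{G'}(\alpha')|_{D'}.
$$
By corestriction, $\ell^i\theta_G(\alpha)|_D$ is divisible by $\ell^{n-i}$.
Since $n$ is arbitrary, the claim follows.

{\em Step 3.} Let $Y_1$ be a resolution of a component of $Y_G$ on which
$\theta_G(\alpha)\neq0$. The exceptional curves have a negative definite
intersection matrix, so this class extends to $\rH^1(Y_1,\Q_\ell)$. It is
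thus a nonzero linear form on the Tate module of the Albanese variety $A$
of $Y_1$. By Step 2, it vanishes on the Tate module of the abelian
subvariety $A'$ generated by the images of the Jacobians of all the curves
$D$ on $Y_1$. So $A'\neq A$.

The nonconstant morphism $Y_1\ra A/A'$ contracts all these curves. There
are infinitely many of them, since the $Z_c$ are nonempty and disjoint.
Hence its image is a curve. Let $Y_1\ra C$ be the Stein factorization. All
but finitely many of its fibers are integral, which gives the result.
\end{proof}

\section{Places}
\label{sect:places}

We say that $x\in\P^1(K)$ {\em specializes} to $x_0\in\P^1(\bar L)$ if, for
every $R\in F(T)$ with $R(x_0)\neq0,\infty$, we have $R(x)\neq0,\infty$ and
$$
\psi(R(x))=R(x_0)^\eps .
$$
Here $\psi$ again takes values in $\hat L$. This relation is invariant
under ${\rm PGL}_2(F)$, and points of $\P^1(F)$ specialize to themselves.

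\begin{lemm}
\label{lemm:unique}
A point $x$ has at most one specialization, and it lies in $\P^1(L^i)$.
\end{lemm}

\begin{proof}
Suppose that $x_0\neq x_0'$ are specializations; we may assume both are
finite. For all $h\in F\setminus\{x_0,x_0'\}$ we get
$(x_0-h)/(x_0'-h)\in l^\times$. Then $F$ lies in the affine $l$-line
through $x_0$ and $x_0'$, which is impossible, since $0,1,u\in F$. By
uniqueness, $x_0$ is fixed by $\Aut(\bar L/L)$.
\end{proof}

\begin{prop}
\label{prop:exist}
Every $x\in K$ has a specialization.
\end{prop}

\begin{proof}
By Lemma~\ref{lemm:height}, we may assume that $x\notin F$ and
$\delta(x)\ne0$. We use Proposition~\ref{prop:pencil}. Put $E:=\kappa(C)$,
and choose $h\in\{u,v\}$ outside $E$; it is transcendental over $E$.

{\em Step 1.} The points $q_c$ are distinct. Let $\Gamma$ be a
positive-dimensional irreducible component of the Zariski closure of
$\{(q_c,c)\}\subset C\times\A^1$; it dominates $C$. Let $\Omega\supset E$
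be an algebraic closure of $\kappa(\Gamma)$, and $x_0\in\Omega$ the second
coordinate. Let $M'$ be the function field of the geometric generic fiber
of $Y_1\times_C\Gamma\ra\Gamma$. We claim that, for $P\in F[T]$ with
$P(x_0)\neq0$, we have $P(x)\neq 0$ and
\begin{equation}
\label{eqn:generic}
\psi(P(x))=P(x_0)^\eps\quad\text{in }\hat M'.
\end{equation}

Indeed, for the points $(q_c,c)$ in a dense open subset of $\Gamma$, the
coefficients of $P$ are $w_c$-integral and $P(c)$ is a $w_c$-unit. By
Lemma~\ref{lemm:local}, $P(x)/P(c)\in1+\mm_{\nu_{w_c}}$, and
$\psi(P(x))=P(c)^\eps$ in $\hat M_{w_c}$. Let $f\in M^\times$ represent
$\psi(P(x))$ modulo $\ell^n$-th powers. Then $f/P(x_0)^\eps$ restricts to
an $\ell^n$-th power on the fibers over a dense set of closed points of
$\Gamma$. The number of geometric components in the fibers of the
associated Kummer cover is generically constant. So $f/P(x_0)^\eps$ is an
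$\ell^n$-th power in $M'$, which proves \eqref{eqn:generic}.

The group $\Aut(\Omega/E)$ acts on $M'$, fixing $M_1$. Taking $P=T-h$, we
find that $(x_0'-h)/(x_0-h)\in\Omega$ for every conjugate $x_0'$ of $x_0$.
Thus $x_0'=x_0$. It follows that $x_0\in E^i$ and $M'=M_1\bar E\subset\bar L$.

{\em Step 2.} Choose a finite extension $L_1\subset\bar L$ of $L$,
containing $x_0$, such that $M'\subset L_1\bar E$ and $\bar E$ is algebraic
over $E_1:=L_1\cap\bar E$. Then $L_1/E_1$ is a function field in one
variable, with $E_1$ algebraically closed in $L_1$. By \eqref{eqn:generic}
and Kummer theory,
$$
\eta(P):=\psi(P(x))/P(x_0)^\eps\in\hat E_1\subset\hat L_1 .
$$
It remains to show that $\eta(P)=1$.

For each $c\in k$, the function $x_0-h-c$ has a zero $w$ on the curve
$L_1/E_1$, and different $c$ give different zeros. These are prime divisors
on one model of $L_1/l$. So we can choose $c$ such that $w$ is admissible,
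the coefficients of $P$ are $w$-integral, and $P(x_0)$ is a $w$-unit. Put
$f:=h+c\in F$. Since $w$ vanishes on $\hat E_1$, we have
$$
w(\psi(x-f))=\eps\, w(x_0-f)\neq0,\qquad w(\psi(1+x-f))=0 .
$$
Lemma~\ref{lemm:local} gives $\nu_w(x-f)>0$, and then
$$
\psi(P(x))=P(f)^\eps=P(x_0)^\eps\quad\text{in }\hat L_{1,w}.
$$
The residue field of $w$ is finite over $E_1$, so $\hat E_1$ injects into
$\hat L_{1,w}$. Hence $\eta(P)=1$.
\end{proof}

We denote the specialization of $x$ by $\phi(x)\in\P^1(L^i)$.

\begin{lemm}
\label{lemm:integral}
Let $w$ be an admissible valuation of a finite extension $L'$ of $L$, and
let $y\in K$ be such that $\phi(y)\in L'$. If $\phi(y)$ is $w$-integral,
then $y$ is $\nu_w$-integral. If $\phi(y)$ is a $w$-unit, then $y$ is a
$\nu_w$-unit.
\end{lemm}

\begin{proof}
Subtracting a $w$-integral element of $F$, we may assume that $\phi(y)$ has
nonconstant residue. Then $\psi(1-1/y)=(1-1/\phi(y))^\eps$ is nontrivial in
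$\hat L'_w$, so $\nu_w(y)\ge0$. For the second claim, apply the first to
$y$ and to $1/y$.
\end{proof}

\begin{prop}
\label{prop:place}
If $\phi(x)$ and $\phi(y)$ are finite, then $\phi(x+y)=\phi(x)+\phi(y)$ and
$\phi(xy)=\phi(x)\phi(y)$.
\end{prop}

\begin{proof}
Let $*$ denote either operation, and put $z:=x*y$. Write $x_0,y_0,z_0$ for
the specializations, and suppose that $z_0$ differs from $t:=x_0*y_0$.
After a finite extension, all these points are defined over $L$. Choose
distinct elements
$$
h_1,h_2,h_3\in k,\qquad h_4\in u+k,\qquad h_5\in v+k,
$$
different from $z_0$ and $t$. Put $\mu(T):=(z_0-T)/(t-T)$, or
$\mu(T):=1/(t-T)$ if $z_0=\infty$.

Choose $h\in\{u,v\}$ with $x_0-h\notin l$. As $f$ runs over $h+k$, the
zeros $w$ of $x_0-f$ run over infinitely many prime divisors of a fixed
normal projective model of $L$. So we may choose $f$ and $w$ such that
\begin{itemize}
\item $u,v,x_0,y_0$ are $w$-integral, and the $t-h_i$ are $w$-units;
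\item if $z_0\neq\infty$, then $z_0-t$ and the $z_0-h_i$ are $w$-units;
\item the residues of $u$ and $v$ are not both in $l$.
\end{itemize}
In particular, $w$ is admissible. We have $\nu_w(x-f)>0$, by
Lemma~\ref{lemm:local}(4). The element $(f*y)-h_i$ specializes to
$(f*y_0)-h_i$, which has the same residue as $t-h_i$. By
Lemma~\ref{lemm:integral}, it is a $\nu_w$-unit, and $y$ is
$\nu_w$-integral. Since $z\equiv f*y \bmod \mm_{\nu_w}$, we get
$$
\psi(z-h_i)=(t-h_i)^\eps\quad\text{in }\hat L_w .
$$

Compare this with the definition of $z_0$, applied to
$R=(T-h_i)/(T-h_1)$. We find that all $\mu(h_i)/\mu(h_1)$ have residues in
$l$. The reduction of $\mu/\mu(h_1)$ is a fractional linear transformation
sending $h_1,h_2,h_3$ into $l$, so it is defined over $l$. Then the
residues of $h_4$ and $h_5$ lie in $l$, contradicting the choice of $w$.
\end{proof}

We can now complete the proof of Theorem~\ref{thm:main}. By
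Proposition~\ref{prop:place},
$$
\mo:=\{x\in K\mid\phi(x)\neq\infty\}
$$
is a ring containing $F$, and $\phi:\mo\ra L^i$ is a ring homomorphism.
Since $\phi(1/x)=1/\phi(x)$, it is the ring of a valuation $\nu$, and
$\ker(\phi)=\mm_\nu$. Taking $R=T$ in the definition of specialization
gives \eqref{eqn:standard}. Finally, for any pair $(\nu,\phi)$ as in the
theorem, each $x$ specializes to its value at the corresponding place. So
uniqueness follows from Lemma~\ref{lemm:unique}. \qed

\end{document}
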